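\documentclass{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,enumerate}

\newcommand{\real}{\mathbb{R}}
\newcommand{\integer}{\mathbb{Z}}
\newcommand{\hyp}{\mathbb{H}^2}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\cycles}{\mathcal{Z}_1}
\newcommand{\poly}{\mathcal{P}}
\newcommand{\comps}{\mathcal{R}}
\newcommand{\lengths}{\mathcal{L}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\arcsinh}{arcsinh}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The width of $1$-cycles in higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

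\begin{abstract}
\noindent On a closed surface every min-max width is a sum of lengths of closed geodesics. We show that this fails, for an open set of metrics, on every closed manifold of dimension at least $3$. For a generic negatively curved metric in these dimensions it fails for all the widths at once. We also prove that in negative curvature every width is realised with multiplicity one.
\end{abstract}

\section{Introduction}

This paper concerns the regularity of the curves produced by Almgren--Pitts min-max theory. Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq2$, and let $\omega_1\leq\omega_2\leq\cdots$ be the widths of its space of mod $2$ one-cycles. Each $\omega_p$ is the mass of a stationary geodesic network \cite{Pi1,Pi2,AA}. One would like this network to be made of closed geodesics.

For surfaces the matter is settled. Calabi and Cao \cite{CC} treated one-parameter families. Aiex \cite{Ai} proved that almost minimising networks have integer density at their junctions, computed the first eight widths of the round sphere, and found a width of an ellipsoid that is realised by a geodesic counted twice. Chodosh and Mantoulidis \cite{CM} then proved that, for all $p$, the width $\omega_p$ belongs to
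\begin{equation*}
\lengths(g)=\{\ell(\gamma_1)+\dots+\ell(\gamma_j): \gamma_1,\dots,\gamma_j \text{ closed geodesics, repetitions allowed}\}.
\end{equation*}
Their proof uses the sine-Gordon equation in the plane and has no counterpart in higher codimension. Two questions remain.

\medskip
\noindent\textbf{\underline{Question 1:}} If $n\geq3$, is $\omega_p(M,g)\in\lengths(g)$, at least for a generic metric?

\smallskip
\noindent\textbf{\underline{Question 2:}} For which metrics are the widths realised with multiplicity one?
\medskip

Much depends on the first question. The Weyl law for $1$-cycles \cite{GL,St} implies that min-max networks equidistribute for generic metrics \cite{LS}, so a positive answer would give equidistributed closed geodesics in every dimension. Index bounds for min-max varifolds in any codimension are studied in \cite{GT}, and networks other than closed geodesics are generically dense \cite{Ta}. As far as we know, however, no metric was known in which such a network is needed to realise a width. As for the second question, multiplicity one is generic for hypersurfaces when $3\leq n\leq7$ \cite{Zh}, but for curves it fails on open sets of metrics on $S^2$ \cite{MSS}.

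We answer Question 1 in the negative on every manifold, and we show that negative curvature is a sufficient condition in Question 2. The results are the following.
\begin{enumerate}[(A)]
\item \emph{For every closed manifold $M$ of dimension $n\geq3$ and every $p_0$, there is a non-empty open set of metrics for which none of $\omega_1,\dots,\omega_{p_0}$ belongs to $\lengths(g)$} (Theorem \ref{main}).
\item \emph{If $n\geq2$ and $g$ has negative sectional curvature, then every $\omega_p$ is the mass of a geodesic network of multiplicity one with at least one junction} (Theorem \ref{multone}).
\item \emph{If $n\geq3$, then for a generic metric of negative sectional curvature no $\omega_p$ belongs to $\lengths(g)$} (Corollary \ref{generic}).
\end{enumerate}
Statements (A) and (C) are about the numbers $\omega_p$ themselves. Hence no choice of min-max sequence or regularisation can realise these widths by closed geodesics.

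The mechanism can be seen in an example. Consider the hyperbolic sphere with three cusps, which is a limit of the classical three-legged starfish (see \cite{Pi2,CC}). In an optimal sweepout two loops come out of two cusps, touch, and leave through the third cusp as a single loop. The figure eight in the middle is a geodesic only because four unit vectors in a plane with zero sum form two opposite pairs. Now pass to a flat $\real$-bundle over this surface, with holonomy given by small translations. The closed geodesic survives but no longer meets itself, whereas the two loops still have to touch. The shortest way for them to do so is at a tetrahedral junction. Statement (A) comes from computing the widths of this example exactly.

Some of our tools are borrowed. Min-max with a bounded number of arcs goes back to \cite{CC,NR}, and the interpolation in the Appendix follows \cite{GL}. The Lusternik--Schnirelmann argument in Section 5 is that of Gromov and Guth \cite{Gr2,Gu}, and linear growth of the widths on long cylinders appears in \cite{So,MSS}. The principle that some fibre of a sweepout must have large fundamental group is in the spirit of \cite{Gr1}.

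Section 2 reduces the widths to families of polygons and explains how to deform these one component at a time. Section 3 collects facts about geodesic networks. We prove (B) and (C) in Section 4 and (A) in Section 5. Section 6 lists what remains open.

\section{Preliminaries}

Manifolds are connected. Metrics are smooth and carry the $C^\infty$ topology. Coefficients are in $\integer_2$ unless stated otherwise. We write $\cycles(M)$ for the space of null-homologous flat $1$-cycles of finite mass, with the flat topology, and $\mass$ for the mass of a cycle or varifold.

\subsection{Sweepouts and the width}

Almgren's construction \cite{Alm} glues an $(n-1)$-dimensional cycle in $\cycles(M)$ into an element of $H_n(M)=\integer_2$. This defines a class $\bar\lambda\in H^{n-1}(\cycles(M))$, see \cite{Gu}.

\begin{definition}
Let $X$ be a finite polyhedron and $p\geq1$. A continuous map $\Phi:X\to\cycles(M)$ is a \textbf{$p$-sweepout} if $\Phi^*\bar\lambda^p\neq0$. It has \textbf{no concentration of mass} if $\sup_{x,q}\|\Phi(x)\|(B(q,r))\to0$ as $r\to0$. The \textbf{$p$-width} $\omega_p(M,g)$ is the infimum of $\sup_x\mass(\Phi(x))$ over all $p$-sweepouts with no concentration of mass.
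\end{definition}

The widths are positive, finite and continuous in $g$. We use four further facts.
\begin{enumerate}[(S1)]
\item If all cycles of a family $\Phi$ avoid a fixed non-empty open set, then $\Phi^*\bar\lambda=0$. Indeed, the glued $n$-cycles miss a point.
\item The width is unchanged if one uses only sweepouts that are continuous in the mass norm \cite[\S2]{LMN}.
\item Two maps $X\to\cycles(M)$ of bounded mass that are uniformly $\varepsilon$-close in the flat norm are homotopic, where $\varepsilon=\varepsilon(M,\dim X)>0$ \cite[\S2]{GL}.
\item If each cycle of a family is a sum of boundedly many arcs from a fixed $C^1$-compact set, then there is no concentration of mass. Otherwise a limit arc would have positive length inside a single point.
\end{enumerate}

\subsection{Polygonal cycles}

Fix $\rho>0$ smaller than a quarter of the convexity radius. A \textbf{segment} is a geodesic of length at most $\rho$, possibly constant.

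\begin{definition}
Let $\poly_{N,K}$ be the space of unordered $N$-tuples $u$ of unoriented arcs such that each arc is a string of $K$ segments, the $2N$ endpoints of the arcs cancel in pairs, and the total length $\ell(u)$ is at most $K\rho$.
\end{definition}

The break points give $\poly_{N,K}$ a compact metrisable topology. An element $u$ determines a mod $2$ cycle $[u]$ and an integral varifold $|u|$. Both depend continuously on $u$, and $\mass([u])\leq\mass(|u|)=\ell(u)$. We write $\supp u$ for the union of the arcs, including the constant ones. It is a finite graph, and its vertices have even degree when the edges are counted with multiplicity. A continuous map $\Psi:X\to\poly_{N,K}$ is a \textbf{polygonal $p$-sweepout} if $[\Psi]$ is a $p$-sweepout. By (S4) it satisfies $\max\ell\circ\Psi\geq\omega_p$. The converse is proved in the Appendix.

\begin{prop}\label{approx}
For every $\varepsilon>0$ there are $N$, $K$ and a polygonal $p$-sweepout $\Psi:X\to\poly_{N,K}$ with $\max\ell\circ\Psi<\omega_p+\varepsilon$.
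\end{prop}

\begin{prop}\label{tight}
Suppose that $\poly=\poly_{N,K}$ admits a polygonal $p$-sweepout, and let $W$ be the infimum of $\max\ell\circ\Psi$ over all of them. Put
\begin{equation*}
\mathcal C=\{u\in\poly:\ell(u)=W \text{ and } |u|\text{ is stationary}\}.
\end{equation*}
For every open set $\mathcal U\supset\mathcal C$ there is a polygonal $p$-sweepout $\Psi:X\to\poly$ such that $\Psi(x)\in\mathcal U$ whenever $\ell(\Psi(x))\geq W$. In particular $\mathcal C\neq\emptyset$.
\end{prop}

\begin{proof}
Choose smooth vector fields $\xi_1,\xi_2,\dots$ with $C^1$-dense span and $\|\xi_i\|_{C^{i+2}}\leq2^{-i}$. For $u\in\poly$ put
\begin{equation*}
\xi_u=-\sum_i\delta|u|(\xi_i)\,\xi_i,\qquad a(u)^2=\sum_i\big(\delta|u|(\xi_i)\big)^2 .
\end{equation*}
Then $\delta|u|(\xi_u)=-a(u)^2$ and $\|\xi_u\|_{C^2}\leq a(u)$. By Taylor's formula, the flow of $\xi_u$ for a small time $\tau$, independent of $u$, shortens $u$ by at least $\tau a(u)^2/2$. After this flow, cut each arc into $K$ pieces of equal length and replace each piece by the segment joining its ends.

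This defines a continuous map $H:\poly\to\poly$. It preserves polygonal $p$-sweepouts, since the flow followed by the geodesic homotopy from the pieces to the segments is flat continuous. Moreover $\ell(Hu)\leq\ell(u)$, and equality implies that $|Hu|=|u|$ is stationary.

Take $\Psi_j$ with $\max\ell\circ\Psi_j\to W$. If $\ell(H\Psi_j(x_j))\geq W$, then every limit point $u$ of $\Psi_j(x_j)$ has $\ell(Hu)=\ell(u)=W$, so $Hu\in\mathcal C$. Hence $H\circ\Psi_j$ has the required property for large $j$.
\end{proof}

\subsection{The space of components}\label{components}

Let $X$ be a compact metric space and $\Psi:X\to\poly_{N,K}$ continuous. Put $Z=\{(x,y):y\in\supp\Psi(x)\}$. Let $\comps$ be the set of pairs $(x,C)$ with $C$ a connected component of $\supp\Psi(x)$, topologised as a quotient of $Z$. This is the monotone-light factorisation of $Z\to X$. Thus $\comps$ is compact and metrisable, and $\{C\subset U\}$ is open in $\comps$ for every open $U\subset M$. Equivalently, the components that meet a given closed set form a closed subset.

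Let $v(x,y)\in T_yM$ be continuous on $Z$ and uniformly Lipschitz along the arcs. Moving each point $y$ to $\exp_y(tv(x,y))$ gives a flat homotopy of $[\Psi]$. A cut-off function on $\comps$ lets us apply it to some components and not to others. In non-positive curvature the norm of a Jacobi field is convex, so
\begin{equation}\label{convex}
\text{the length of an arc is a convex function of $t$ along a geodesic homotopy.}
\end{equation}

Suppose now that the components in some open part of $\comps$ lie in a region isometric to part of a complete manifold $Y$ of non-positive curvature, and have length at most $L$. We call $C$ \textbf{trivial} if the image of $\pi_1(C)$ in $\pi_1(Y)$ is trivial, and \textbf{elementary} if this image is trivial or cyclic. A small connected neighbourhood of $C$ has the same image, so both conditions are open in $\comps$.

A \textbf{centre} of a trivial component assigns to each lift $\tilde C$ a point $c$ of the universal cover $\tilde Y$, equivariantly. Centres can be chosen continuously on the set of trivial components, with
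\begin{equation}\label{centre}
d(c,y)\leq L+1\quad\text{for all } y\in\tilde C .
\end{equation}
Indeed, a point of $\tilde C$ serves for all nearby components. These local choices are combined with a partition of unity and the centre of mass in $\tilde Y$, which preserves \eqref{centre} because balls are convex.

\section{Geodesic Networks}

\begin{definition}
A \textbf{geodesic network} is a stationary integral $1$-varifold in $M$.
\end{definition}

By \cite{AA}, a geodesic network is a finite embedded graph whose edges are geodesics with positive integer multiplicities. A \textbf{junction} is a point from which at least three distinct edges issue. A network without junctions is supported on disjoint simple closed geodesics. By Allard's compactness theorem and the monotonicity formula \cite{All}, a sequence of networks of bounded mass has a subsequence converging to a network, and the supports converge in Hausdorff distance.

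\begin{lemma}\label{open}
For each $p$, the set of metrics with $\omega_p(M,g)\notin\lengths(g)$ is open.
\end{lemma}

\begin{proof}
Suppose that $g_j\to g$ and $\omega_p(g_j)\in\lengths(g_j)$. Closed geodesics of $g_j$ have length bounded away from zero, so boundedly many are involved. Along a subsequence they converge to closed geodesics of $g$ with total length $\omega_p(g)$.
\end{proof}

The next lemma removes accidental coincidences of length.

\begin{lemma}\label{sard}
Let $\psi\geq0$ be smooth, $g_s=e^{2s\psi}g$ and $c>0$. For almost every $s\in\real$, every geodesic network of $g_s$ with mass $c$ is contained in $\{\psi=0\}$.
\end{lemma}

\begin{proof}
Subdivide a network $V$ of $g_s$ into short edges. The tuple $x$ of its vertices is a critical point of $E(s,\cdot)$, where
\begin{equation*}
E(s,x)=\sum_{\text{edges } ij}m_{ij}\,d_{g_s}(x_i,x_j)
\end{equation*}
is smooth near $(s,x)$. There are countably many such functions, one for each weighted graph. If $V$ is not contained in $\{\psi=0\}$, then $\partial_sE=\int\psi\,d\|V\|>0$. So $\{E=c\}$ is locally the graph of a smooth function $s=\sigma(x)$, and our $s$ is a critical value of $\sigma$. Countably many local graphs cover all cases, and Sard's theorem applies to each.
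\end{proof}For the rest of this section $M$ has negative sectional curvature. Let $V$ be a geodesic network with support $G$. Add vertices so that every edge $e$ is a segment. Write $m_e$ for the multiplicity of $e$, $I_e$ for its closed middle third, and $O_r$ for the open $r$-neighbourhood of $G$. Fix $r<\rho/4$ so small that $O_{4r}$ consists of disjoint tubes
\begin{equation*}
T_e=\{(s,y):s\in I_e,\ |y|<4r\},
\end{equation*}
written in Fermi coordinates, together with one connected piece around each vertex. Because of the curvature assumption, the coordinate $s$ does not increase lengths.

A \textbf{profile} $\kappa=(\kappa_e)$ is a collection of smooth non-decreasing surjections $\kappa_e:I_e\to e$ that are constant near the ends of $I_e$. It defines a smooth map $F_\kappa:O_{4r}\to G$, which sends $(s,y)\in T_e$ to $\kappa_e(s)$ and sends the piece around a vertex to that vertex. Minimising geodesics give a homotopy from the inclusion to $F_\kappa$. Suppose that a finite collection of segments in $O_{4r}$ meets the disc of $T_e$ over $s$ in $n_e(s)$ points, counted with multiplicity. By the area formula, its image under $F_\kappa$ has length
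\begin{equation}\label{area}
\sum_e\int_{I_e}\kappa_e'(s)\,n_e(s)\,ds .
\end{equation}

\begin{prop}\label{finite}
Let $M$ be negatively curved and $c>0$. For some $\varepsilon>0$, there are only finitely many geodesic networks with mass in $[c,c+\varepsilon]$, and all of them have mass $c$.
\end{prop}

\begin{proof}
Otherwise there are distinct networks $V_j\to V$ with $\mass(V_j)\geq\mass(V)=c$. Use the notation above for $V$. For large $j$, the support of $V_j$ lies in $O_r$ and $\|V_j\|(T_e)<(m_e+1)\ell(I_e)$. Hence $n_e(s)\leq m_e$ on a set of positive measure. At a regular value that is not attained at a vertex, $n_e$ is locally constant. So there is an open interval in $I_e$ on which $n_e\leq m_e$ and over which $V_j$ has no junction. Choose a profile with each $\kappa_e'$ supported in that interval.

Let $l(t)$ be the length of $V_j$ along the geodesic homotopy to $F_\kappa$, and let $v$ be the initial velocity field. The function $l$ is convex, $l'(0)=0$ by stationarity, and $l(1)\leq\mass(V)\leq l(0)$ by \eqref{area}. Therefore $l$ is constant. Since the curvature is negative, $l''(0)=0$ forces $v$ to be tangent to every edge of $V_j$.

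At a junction $y$ of $V_j$ two of the edges are not parallel, so $v(y)=0$. Thus $y=F_\kappa(y)$, which is a vertex of $G$ by the choice of $\kappa$. It follows that $V_j$ consists of closed geodesics and of geodesics joining vertices of $G$, with bounded total length. In negative curvature there are finitely many of these, which is a contradiction.
\end{proof}

\section{The width in negative curvature}

We now show that a sweepout can be pushed off any network that has a multiple edge. The cycles near the network are moved almost all the way onto it. If we stop a time $\delta$ before the end, convexity leaves a gain of order $\delta$. The parallel strands can then be pinched together at a cost of order $\delta^2$, after which they cancel mod $2$.

Let $M$ be negatively curved and fix $\poly=\poly_{N,K}$. For a geodesic network $V$ of mass $L$, put $\mathcal C_V=\{u\in\poly:|u|=V\}$. This is a compact set. We keep the notation of Section 3.

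\begin{lemma}\label{slices}
There are an open neighbourhood $\mathcal U_V$ of $\mathcal C_V$ and profiles $\kappa^u$, depending continuously in $C^\infty$ on $u\in\mathcal U_V$, such that:
\begin{enumerate}[(i)]
\item the length of $u$ outside $O_r$ is less than $r$;
\item if $(\kappa_e^u)'(s)\neq0$, then $u$ meets the disc of $T_e$ over $s$ transversally in exactly $m_e$ points, counted with multiplicity, and these points lie in $O_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $u_0\in\mathcal C_V$, choose in the interior of each $I_e$ a closed interval whose discs contain no break point of $u_0$. The non-constant segments of $u_0$ lie in $G$. So exactly $m_e$ segments meet these discs, and each of them crosses all the discs at their centres. A profile with derivative supported in these intervals satisfies (ii) for all $u$ near $u_0$. Condition (i) also holds near $u_0$. Finally, (ii) is preserved under convex combinations of profiles, so we may use a partition of unity.
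\end{proof}

\begin{lemma}\label{collapse}
Let $X$ be a compact metric space and $\Psi:X\to\mathcal U_V$ continuous. There is a geodesic homotopy $u_t$, $0\leq t\leq1$, of the arcs of $u=\Psi(x)$, continuous in $x$, such that $|u_1|=V$ and
\begin{equation}\label{gain}
\ell(u_t)\leq(1-t)\ell(u)+tL .
\end{equation}
Suppose moreover that $V$ has an edge of multiplicity at least $2$. Then there are $c_0,C_0>0$ such that, for all small $\delta>0$, the family $u_{1-\delta}$ has a further homotopy $u_{1-\delta}^\sigma$, $0\leq\sigma\leq1$, with
\begin{equation}\label{pinch}
\ell(u^\sigma_{1-\delta})\leq\ell(u_{1-\delta})+C_0\delta^2,\qquad \mass([u^1_{1-\delta}])\leq L-c_0 .
\end{equation}
These families of cycles have no concentration of mass.
\end{lemma}

\begin{proof}
Let $\comps$ be the space of components of $\Psi$. Let $\comps_0$ be the open set of those that miss $\overline{O_r}$, and $\comps_1$ its complement. By Lemma \ref{slices}(i), the components in $\comps_1$ lie in $O_{2r}$, and those in $\comps_0$ have length less than $r$ and so are trivial. If a component in $\comps_0$ lies in $O_{4r}$, then $F_{\kappa^u}$ is constant on it, by Lemma \ref{slices}(ii).

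Choose continuous centres $c$ on $\comps_0$. Choose also a continuous $\chi:\comps\to[0,1]$ that is supported in $\{C\subset O_{4r}\}$ and equals $1$ near $\comps_1$. Where $\chi=1$, we move $C$ by the geodesic homotopy to $F_{\kappa^u}$. Elsewhere we lift to the universal cover and contract $C$ along geodesics to the point a fraction $\chi$ of the way from $c$ to $F_{\kappa^u}(C)$. These prescriptions fit together continuously. At time $1$ the components in $\comps_0$ have become points. By Lemma \ref{slices}(ii), the others cover almost every point of each edge $e$ exactly $m_e$ times. Hence $|u_1|=V$, and \eqref{gain} follows from \eqref{convex}.

Every segment is being composed with smooth maps from a $C^\infty$-compact family. Therefore (S4) applies, and $u_{1-\delta}$ is $O(\delta)$-close to $u_1$ in $C^1$ on each segment. Here and below the constants are uniform in $x$.

Now let $m_e\geq2$. Choose a smooth $\phi:I_e\to[0,1]$ that vanishes near the ends of $I_e$ and equals $1$ near a closed subinterval $e'$. Define $S_\sigma:O_{4r}\to O_{4r}$ by
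\begin{equation*}
S_\sigma(s,y)=(s,(1-\sigma\phi(s))y)\quad\text{on }T_e,
\end{equation*}
and as the identity elsewhere. Take a cut-off $\chi'$ that is supported in $\{\chi=1\}$ and equals $1$ on $\comps_1$. Let $u^\sigma_{1-\delta}$ be obtained by applying $S_{\sigma\chi'}$ to the image of each component at time $1-\delta$. Again (S4) applies.

Where $\chi'\neq0$ the curve $u_1$ lies in $G$. So an arc $\alpha=(s,y)$ of $u_{1-\delta}$ that is moved satisfies $|y|+|\dot y|=O(\delta)$. In Fermi coordinates along a geodesic the metric is $ds^2+|dy|^2+O(|y|^2)$. The squared speed of the new arc is therefore at most
\begin{equation*}
(1+O(\delta^2))\Big(\dot s^2+\big(|\dot y|+|\phi'||\dot s||y|\big)^2\Big)\leq|\dot\alpha|^2+O(\delta^2)|\dot\alpha| .
\end{equation*}
Thus the speed grows by at most $O(\delta^2)$, which gives the first inequality in \eqref{pinch}.

For the second, consider the points of the components in $\comps_1$ that $u_1$ sends to $e'$. They account for length $m_e\ell(e')$ of $u_1$, so the remaining part of $u^1_{1-\delta}$ has length at most $L-m_e\ell(e')+O(\delta)$. In $u^1_{1-\delta}$ these points lie in a subarc of $e$ of length $\ell(e')+O(\delta)$. The mass of a mod $2$ cycle is at most the measure of its support. Hence
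\begin{equation*}
\mass([u^1_{1-\delta}])\leq L-(m_e-1)\ell(e')+O(\delta),
\end{equation*}
and we may take $c_0=\ell(e')/2$.
\end{proof}

\begin{theorem}\label{multone}
Let $(M,g)$ be a closed manifold of dimension $n\geq2$ with negative sectional curvature. For every $p\geq1$ there is a geodesic network of mass $\omega_p(M,g)$ in which all edges have multiplicity one, all junctions have even valence, and at least one junction occurs.
\end{theorem}

\begin{proof}
Put $L=\omega_p$ and take $\varepsilon$ from Proposition \ref{finite} with $c=L$. By Proposition \ref{approx} we may choose $\poly$ so that the number $W$ of Proposition \ref{tight} lies in $[L,L+\varepsilon)$. Since $W$ is the mass of a network, $W=L$. Moreover $\mathcal C$ is a finite disjoint union of non-empty sets $\mathcal C_V$. Shrink the neighbourhoods $\mathcal U_V$ so that they are disjoint. Proposition \ref{tight} gives a polygonal $p$-sweepout $\Psi:X\to\poly$ for which $\{\ell\circ\Psi\geq L\}$ is covered by the disjoint open sets $X_V=\Psi^{-1}(\mathcal U_V)$. In particular the sets $X_V^+=X_V\cap\{\ell\circ\Psi\geq L\}$ are compact.

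Each of these networks has the form $|u|$, so its vertices have even degree, counted with multiplicity. If the theorem fails, each $V$ therefore falls under one of the following cases.

\emph{Case 1: $V$ is a disjoint union of simple closed geodesics of multiplicity one.}
Let $u\in\mathcal U_V$. The components of $u$ that meet $\overline{O_r}$ form a cycle in the tubular neighbourhood $O_{2r}$. This cycle crosses some normal disc of each geodesic exactly once. So its nearest point projection has odd degree over each geodesic, and $\ell(u)\geq L$. Hence $X_V=X_V^+$ is both open and closed in $X$. By Lemma \ref{collapse} and (S1), the class $\bar\lambda$ vanishes on $X_V$. We delete $X_V$ from $X$, and what remains is still a $p$-sweepout.

\emph{Case 2: $V$ has a multiple edge.}
Choose continuous functions $a,b:X_V\to[0,1]$ with compact support, such that $b=1$ near $X_V^+$ and $a=1$ on the support of $b$. There is $\eta>0$ such that $\ell\circ\Psi\leq L-\eta$ at all points of $\supp a$ where $b<1$. Apply Lemma \ref{collapse} over $\supp a$. Replace $u=\Psi(x)$ by $u_{a(x)(1-\delta)}$ where $b(x)=0$, and by $u_{1-\delta}^{b(x)}$ where $a(x)=1$. By \eqref{gain} and \eqref{pinch}, the new cycles over $\supp a$ have mass at most
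\begin{equation*}
L-\delta\eta+C_0\delta^2\ \text{ where } b<1,\qquad L-c_0\ \text{ where } b=1 .
\end{equation*}
Both numbers are less than $L$ when $\delta$ is small.

The new family is homotopic to the old one and has no concentration of mass. Where it has not been changed, the length is bounded away from $L$ by compactness. We have obtained a $p$-sweepout with $\sup\mass<\omega_p$, which is impossible.
\end{proof}

On a surface, the junctions given by this theorem may be crossings of closed geodesics. In higher dimensions such crossings disappear after a perturbation.

\begin{corollary}\label{generic}
Let $n\geq3$. For each $p$, the condition $\omega_p(M,g)\notin\lengths(g)$ is open and dense among negatively curved metrics on $M$. Hence it holds for all $p$ on a residual set of such metrics.
\end{corollary}

\begin{proof}
Openness is Lemma \ref{open}. Suppose that $\omega_p\in\lengths$ on a non-empty open set of negatively curved metrics. When $n\geq3$, the prime closed geodesics of a generic metric are simple and pairwise disjoint \cite{Ra}. Choose such a metric $g$ in the open set, and put $c=\omega_p(g)$. Let $A$ be the union of the finitely many closed geodesics of length at most $c+1$. Take a smooth $\psi\geq0$ whose zero set is $A$, and put $g_s=e^{2s\psi}g$.

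For small $s\geq0$ the metric $g_s\geq g$ is negatively curved, so each non-trivial free homotopy class contains exactly one closed geodesic. The curves in $A$ remain geodesics, with the same lengths. Therefore $\lengths(g_s)\cap[0,c+1]$ is a finite set independent of $s$, and by continuity $\omega_p(g_s)=c$. For each such $s$, Theorem \ref{multone} gives a network of mass $c$ with a junction. It cannot be contained in $A$, which is a disjoint union of circles. This contradicts Lemma \ref{sard}.
\end{proof}

\section{The width of a twisted product}

In this section $n\geq3$ and $k=n-2$.

\subsection{The model}

Let $\Gamma$ be the level two congruence subgroup of $PSL_2(\integer)$. It is freely generated by
\begin{equation*}
a(w)=w+2,\qquad b(w)=\frac{w}{1-2w}.
\end{equation*}
The surface $\Sigma=\hyp/\Gamma$ is a sphere with three cusps, which correspond to $a$, $b$ and $ab$. For $t=(t_1,t_2)$ with $t_1,t_2>0$, let $\theta:\Gamma\to\real$ be the homomorphism with $\theta(a)=t_1$ and $\theta(b)=t_2$. Put
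\begin{equation*}
Y_t=(\hyp\times\real^k)/\Gamma,\qquad\gamma(w,z)=(\gamma w,\,z+\theta(\gamma)e_1).
\end{equation*}
This is a complete $n$-manifold of non-positive curvature. Translations of $\real^k$ act on it by isometries, written $y\mapsto y+z$. It is a principal $\real^k$-bundle over $\Sigma$, so it is equivariantly diffeomorphic to $\Sigma\times\real^k$. Define
\begin{equation*}
\mu(t)=\inf\{d(y,\alpha y)+d(y,\beta y):\ y\in\hyp\times\real^k,\ \alpha,\beta\in\Gamma,\ \alpha\beta\neq\beta\alpha\}.
\end{equation*}

\begin{lemma}\label{mu}
Let $D(\sigma)=2\arcsinh(e^\sigma)$. If $t$ is small, the infimum above is attained with $(\alpha,\beta)=(a,b)$, and
\begin{equation}\label{formula}
\mu(t)=\min_{\sigma\in\real}\Big(\sqrt{D(-\sigma)^2+t_1^2}+\sqrt{D(\sigma)^2+t_2^2}\Big).
\end{equation}
For almost every small $t$, no positive integer multiple of $\mu(t)$ is a sum of lengths of closed geodesics of $Y_t$.
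\end{lemma}

\begin{proof}
Write $d_\gamma(w)$ for the displacement of $\gamma$ in $\hyp$. Its displacement in $\hyp\times\real^k$ is $(d_\gamma^2+\theta(\gamma)^2)^{1/2}$. Put $l_0=D(0)$, so that $\cosh l_0=3$. We first show that there is $\varepsilon_0>0$ such that $d_\alpha+d_\beta\geq2l_0+\varepsilon_0$ for all non-commuting pairs, except those conjugate in $PSL_2(\integer)$ to $(a^{\pm1},b^{\pm1})$.

Traces in $\Gamma$ are congruent to $2$ mod $4$, so a hyperbolic $\alpha$ has $d_\alpha\geq2l_0$. If $d_\alpha(w)\leq2l_0+1$, then $w$ projects to a fixed compact part of $\Sigma$, where $d_\beta$ has a uniform positive lower bound. This deals with the pairs that contain a hyperbolic element.

Now let $\alpha$ and $\beta$ be parabolic. After conjugation, $\alpha=a^j$ and $\beta$ is the $j'$-th power of a primitive parabolic element fixing a reduced fraction $r/s$. Then
\begin{equation*}
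\sinh\frac{d_\alpha}2=\frac{|j|}{\operatorname{Im}w},\qquad\sinh\frac{d_\beta}2=\frac{|j'|\,|sw-r|^2}{\operatorname{Im}w}.
\end{equation*}
The product is at least $|jj'|s^2$. Since $\log\sinh$ is concave, $d_\alpha+d_\beta\geq4\arcsinh\sqrt{|jj'|s^2}$. This gives the gap unless $|j|=|j'|=|s|=1$, which is the exceptional case.

For the pair $(a,b)$, the same formulas show that the best $w$ has the form $ie^\sigma$, and there $d_a=D(-\sigma)$ and $d_b=D(\sigma)$. So this pair gives the right side of \eqref{formula}, which is at most $2l_0+t_1+t_2$. Any other exceptional pair belongs to two different cusps. It gives the same expression with $t_1,t_2$ replaced by two of the three numbers $t_1,t_2,t_1+t_2$, and this is no smaller. We have proved \eqref{formula} for $t_1+t_2<\varepsilon_0$.

Let $E(\sigma,\tau_1,\tau_2)$ be the function minimised in \eqref{formula}, with $\tau_i=t_i^2$. We have $D'>0$ and $D''>0$. At the origin,
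\begin{equation*}
E_\sigma=0,\qquad E_{\sigma\sigma}=2D''(0),\qquad E_{\sigma\tau_1}=-E_{\sigma\tau_2}=\frac{D'(0)}{2l_0^2},\qquad E_{\tau_1\tau_2}=0 .
\end{equation*}
Hence $\mu$ extends analytically near $t=0$, and the coefficient of $t_1^2t_2^2$ in its Taylor series is $-E_{\sigma\tau_1}E_{\sigma\tau_2}/E_{\sigma\sigma}>0$.

A closed geodesic of $Y_t$ projects to a closed geodesic of $\Sigma$, of length $l$ say. Its own length is $(l^2+(j_1t_1+j_2t_2)^2)^{1/2}$ with $j_1,j_2\in\integer$. Here the coefficient of $t_1^2t_2^2$ is $-3j_1^2j_2^2/(4l^3)\leq0$. So $p\mu$ differs, as an analytic function, from every finite sum of such lengths. There are countably many equations to avoid, and each defines a null set.
\end{proof}

From now on we fix a small $t$ with this last property, and write $Y=Y_t$ and $\mu=\mu(t)$. Let $V_0\subset Y$ be the pair of geodesic loops, in the classes $a$ and $b$ and with a common base point, that attains $\mu$. We take $t$ so small that both loops have length greater than $1$ and $t_1+t_2<1$.

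\subsection{The lower bound}

\begin{lemma}\label{euler}
Let $C\subset Y$ be a finite connected graph whose vertices have even degree, edges being counted with multiplicity. If $C$ is not elementary, its length is at least $\mu$.
\end{lemma}

\begin{proof}
Lift an Euler circuit of $C$ to a path $c:[0,1]\to\tilde Y$, and write $c(1)=\gamma c(0)$. The image of $\pi_1(C)$ is generated by the elements $\alpha$ such that $c(s')=\alpha c(s)$ for some $s<s'$.

We may assume that $\gamma\neq1$. Indeed, some such $\alpha$ is non-trivial. If $\gamma=1$, reversing the circuit on $[s,s']$ gives an Euler circuit in the class $\alpha^{-2}\neq1$.

The centraliser of $\gamma$ is cyclic, so some such $\alpha$ does not commute with $\gamma$. Then it does not commute with $\beta=\alpha^{-1}\gamma$ either. For $y=c(s)$, the two parts of the circuit join $y$ to $\alpha y$ and $\alpha y$ to $\gamma y$. So the length is at least $d(y,\alpha y)+d(y,\beta y)\geq\mu$.
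\end{proof}

\begin{prop}\label{lower}
Given $p_0$, there is a compact domain $\Omega\subset Y$ with the following property. If a closed Riemannian $n$-manifold $(M,g)$ contains an isometric copy of $\Omega$, then $\omega_p(M,g)\geq p\mu$ for all $p\leq p_0$.
\end{prop}

\begin{proof}
Put $L=p_0\mu$, and fix disjoint closed horoball neighbourhoods of the three cusps of $\Sigma$. For $1\neq\gamma\in\Gamma$, the \textbf{core} of $\gamma$ is the product with $\real^k$ of its axis, if $\gamma$ is hyperbolic, or of its horoball, if $\gamma$ is parabolic. It is a closed convex subset of $\tilde Y$, and it depends only on the maximal cyclic subgroup containing $\gamma$.

We use only the cores of elements that move some point by at most $3L$. These project into $A=A'\times\real^k$, where $A'\subset\Sigma$ is the union of the cusp neighbourhoods and finitely many closed geodesics. Displacement tends to infinity uniformly with the distance from the core. So there is $D_0$ such that $d(y,\gamma y)\leq3L$ implies that $y$ is at distance less than $D_0$ from the core of $\gamma$.

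Put $R=D_0+2L+3$. Choose points $q_1,\dots,q_{p_0}\in Y\setminus A$ at mutual distances greater than $3R$. Let $\Omega$ be a compact domain containing all the balls $B(q_i,3R)$.

\begin{claim}
Let $X'$ be a finite polyhedron and $\Psi:X'\to\poly_{N,K}$ a continuous family of null-homologous cycles in $M$ with $\ell\leq L$. If all components that meet $\bar B(q_i,R)$ are elementary, then $[\Psi]^*\bar\lambda=0$.
\end{claim}

To prove the claim, let $\comps'$ be the open set of components contained in $B(q_i,R)$. Let $\comps''\subset\comps'$ be the relatively closed set of non-trivial ones. Each lift of a component $C\in\comps''$ has infinite cyclic stabiliser, which determines a core. Through each point of $C$ there is a non-contractible loop in $C$ of length at most $3L$. So all points of the lift are at distance less than $D_0$ from this core.

We extend this assignment of cores to a neighbourhood of $\comps''$. Consider all equivariant assignments of cores to the lifts of a component in $\comps'$. Each of them extends to the lifts of a small connected neighbourhood of the component, and hence to nearby components. They therefore form the stalks of a sheaf on $\comps'$. Our assignment is a continuous section over $\comps''$, because a non-trivial subgroup of a cyclic group has the same core. A section over a closed subset of a metrisable space extends to an open neighbourhood \cite[II.3.3]{Go}, which we call $\mathcal N$. After shrinking $\mathcal N$, the lifts of the components in $\mathcal N$ are still within $D_0$ of their cores. Write $\pr$ for the nearest point projection to the core. It is $1$-Lipschitz.

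Choose continuous centres $c$ on $\comps'\setminus\comps''$ satisfying \eqref{centre}. Choose a continuous $\zeta:\comps'\to[0,2]$ with $\zeta=0$ near $\comps''$ and $\zeta=2$ near $\comps'\setminus\mathcal N$. Let $[y,y']_s$ denote the point a fraction $s$ of the way along the geodesic from $y$ to $y'$. On the lifts of a component define
\begin{equation*}
F(y)=\begin{cases}\pr([y,c]_\zeta)&\text{if }\zeta\leq1,\\ [\pr(c),c]_{\zeta-1}&\text{if }\zeta\geq1.\end{cases}
\end{equation*}
The centre is not needed where $\zeta=0$, and the core is not needed where $\zeta=2$. The map $F$ is equivariant, continuous in all variables, and $1$-Lipschitz on each component. It moves points by at most $D_0+L+1$. It sends each component either into $A$ or to a single point.

The components that meet $\bar B(q_i,D_0+L+2)$ form a compact subset of $\comps'$. Take a cut-off $\chi$ that equals $1$ on this subset and has compact support in $\comps'$. Run the geodesic homotopy towards $F$ on each component for time $\chi$. It takes place inside $\Omega$. At the end, the components with $\chi=1$ lie in $A$ or are points, and the others miss $B(q_i,1)$. Thus all the resulting cycles avoid the non-empty open set $B(q_i,1)\setminus A$. The claim follows from (S1).

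Now suppose that $\omega_p<p\mu$ for some $p\leq p_0$. By Proposition \ref{approx} there is a polygonal $p$-sweepout $\Psi:X\to\poly_{N,K}$ with $\ell<p\mu$. Let $X_i$ be the set of $x$ such that all components of $\supp\Psi(x)$ meeting $\bar B(q_i,R)$ are elementary. It is open, since the non-elementary components that meet a closed ball form a compact subset of $\comps$. By the claim, $\bar\lambda$ vanishes on every compact subpolyhedron of $X_i$, and hence on $X_i$.

If $X_1,\dots,X_p$ covered $X$, the cup power $\bar\lambda^p$ would vanish. So some $x$ belongs to none of them. Then $\Psi(x)$ has a non-elementary component meeting each of the $p$ balls. These components are distinct, because the balls are more than $L$ apart. Lemma \ref{euler} gives $\ell(\Psi(x))\geq p\mu$, a contradiction.
\end{proof}

\subsection{Sweepouts}

The following construction is standard; compare \cite{Gu}.

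\begin{lemma}\label{sum}
If $\phi:S^{n-1}\to\cycles(M)$ is a $1$-sweepout with no concentration of mass, then $\omega_p\leq p\sup\mass(\phi)$ for all $p$.
\end{lemma}

\begin{proof}
Let $X$ be the $p$-th symmetric product of $S^{n-1}$, and put $\Phi\{x_1,\dots,x_p\}=\sum\phi(x_i)$. Fix a point $y=\{y_1,\dots,y_p\}$ with distinct entries. The set of tuples that omit $y_i$ is contractible, so $\Phi^*\bar\lambda$ lifts to a class $\lambda_i$ relative to this set. The class $\lambda_i$ is non-zero on the sphere obtained by varying only the $i$-th entry of $y$.

Near $y$ the space $X$ is a product of $p$ discs, and $\lambda_i$ is therefore the pull-back of the generator of the local cohomology of the $i$-th disc. So $\lambda_1\cup\dots\cup\lambda_p$ generates $H^{p(n-1)}(X,X\setminus y)$. The singular set of $X$ has codimension $n-1\geq2$, so $X$ has a mod $2$ fundamental class. The class $\Phi^*\bar\lambda^p$ is non-zero on it.
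\end{proof}

\begin{prop}\label{upper}
Let $\Omega\subset Y$ be a compact domain. Every closed $n$-manifold $M$ has a metric $g$ that contains an isometric copy of $\Omega$ and satisfies $\omega_p(M,g)\leq p\mu$ for all $p$.
\end{prop}

\begin{proof}
Identify $\Sigma$ with the plane minus two points, the cusp of $ab$ being at infinity. Then $Y=\Sigma\times\real^k$ is an open subset of $\real^n$, which we regard as a chart of $M$. Let $\Omega'\subset Y$ be a compact neighbourhood of $\Omega$.

\emph{Step 1: a map with short level curves.}
Take a compact polygonal pair of pants $\Pi\subset\Sigma$ whose boundary lies far out in the cusps. It is PL homeomorphic to three cylinders glued along a figure eight $E$ whose lobes represent $a$ and $b$. Let $h:\Pi\to[0,1]$ be the height function of the cylinders. It equals $0$ on the two inner boundary circles, $1/2$ on $E$, and $1$ on the outer circle.

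Deep in each cusp the peripheral class contains loops of length less than $1$, since $t_1+t_2<1$. Homotope the inclusion $\Pi\times\{0\}\to Y$ so that $E$ goes onto $V_0$ and the boundary circles go to such loops. We can do this while keeping the boundary away from all translates of $\Omega'$. Then replace each vertical line of each cylinder by the geodesic homotopic to it with fixed ends. The result is a piecewise smooth map $\Theta_0:\Pi\to Y$. By \eqref{convex},
\begin{equation}\label{levels}
\ell\big(\Theta_0(h^{-1}(s))\big)\leq\mu\quad\text{for all }s\in[0,1].
\end{equation}

For a large cube $Q\subset\real^k$ centred at $0$, put $\Theta(w,z)=\Theta_0(w)+z$ on $\Pi\times Q$. This map is homotopic to the inclusion through maps that keep $\partial(\Pi\times Q)$ outside $\Omega'$. Apply homotopy extension in $M\setminus\Omega'$ and then smooth. We obtain an extension to a piecewise smooth map $\Theta:M\to M$ that is homotopic to the identity, with $\Theta^{-1}(\Omega')$ contained in the interior of $\Pi\times Q$.

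\emph{Step 2: a sweepout of $M$.}
Fill the two holes of $\Pi$ to get a disc $\Delta$. Extend $h$ over the holes as a cone, with value $-1$ at their centres. Choose a smooth triangulation of $M$ in which $\Delta\times Q$ is a subpolyhedron, and put $f(w,z)=(h(w),z)\in\real^{n-1}$ on $\Delta\times Q$. Let $B$ be a compact neighbourhood of $f(\Theta^{-1}(\Omega'))$ in the interior of $[0,1]\times Q$.

The boundary of $\Delta\times Q$ is mapped into the contractible polyhedron
\begin{equation*}
(\{1\}\times Q)\cup([-1,1]\times\partial Q).
\end{equation*}
Extend $f$ to a PL map on $M$ that sends the rest of $M$ into this polyhedron. Subdivide so that $f$ is affine on simplices and $\Delta\times Q$ is a full subcomplex. Then perturb the values of $f$ slightly at the vertices outside $\Delta\times Q$. For a generic perturbation, $f$ has rank $n-1$ on every $n$-simplex, and $f^{-1}(B)\subset\Pi\times Q$.

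For generic $y\in\real^{n-1}$ the fibre $f^{-1}(y)$ is a mod $2$ cycle, with at most one line segment in each simplex. By the rank condition, the preimage of a generic line segment $[y,y']$ has area $O(|y-y'|)$. So the fibres extend to a flat continuous family on $S^{n-1}=\real^{n-1}\cup\{\infty\}$, whose members are sums of boundedly many line segments in $f^{-1}(y)$. This family glues to the fundamental class of $M$. Since $\Theta$ is homotopic to the identity, $\phi(y)=\Theta_\#f^{-1}(y)$ is also a $1$-sweepout. It has no concentration of mass, by (S4).

\emph{Step 3: the metric.}
Let $\hat g$ be a metric on $M$ that agrees with that of $Y$ near $\Omega'\cup\Theta(\Pi\times Q)$. For generic $y\in B$, the cycle $\phi(y)$ is a translate of a curve in \eqref{levels}, so its $\hat g$-mass is at most $\mu$. For $y\notin B$ the cycle $\phi(y)$ misses $\Omega'$, and its $\hat g$-mass is bounded.

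Put $g=\varphi^2\hat g$, where $0<\varphi\leq1$ is smooth, equals $1$ on $\Omega$, and is sufficiently small outside $\Omega'$. Then $\mass(\phi(y))\leq\mu$ for generic $y$, and hence for all $y$ by lower semicontinuity. Lemma \ref{sum} completes the proof.
\end{proof}

We can now answer Question 1 on an arbitrary manifold.

\begin{theorem}\label{main}
Let $M$ be a closed manifold of dimension $n\geq3$, and let $p_0\geq1$. There is a metric $g_0$ on $M$ such that:
\begin{enumerate}[(i)]
\item $\omega_p(M,g_0)=p\mu$ for $p=1,\dots,p_0$, where $\mu$ is given by \eqref{formula};
\item for every metric $g$ near $g_0$, none of $\omega_1(M,g),\dots,\omega_{p_0}(M,g)$ is a sum of lengths of closed geodesics of $g$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\Omega$ from Proposition \ref{lower}, and then a metric $g'$ from Proposition \ref{upper}. Let $\psi\geq0$ be a smooth function on $M$ whose zero set is $\Omega$. For $s<0$, the metric $e^{2s\psi}g'$ is at most $g'$ and agrees with $g'$ on $\Omega$. By the two propositions it satisfies (i).

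By Lemma \ref{sard} we can choose $s<0$ so that, for $g_0=e^{2s\psi}g'$, every network of mass $p\mu$ with $p\leq p_0$ is contained in $\Omega$. A finite union of closed geodesics, counted with multiplicity, is a network. So if $p\mu\in\lengths(g_0)$, then $p\mu$ is a sum of lengths of closed geodesics of $Y$. This is excluded by our choice of $t$ in Lemma \ref{mu}. Thus (ii) holds at $g_0$, and by Lemma \ref{open} it holds near $g_0$.
\end{proof}

\section{Further Problems}

We expect that, for a generic metric on any closed manifold of dimension at least $3$, only finitely many widths belong to $\lengths(g)$. We have not proved this. A union of distinct, disjoint, simple closed geodesics of total length $\omega_p$ has index $O(p^{(n-1)/n})$, which is much less than the number $(n-1)p$ of parameters. The difficulty lies with high multiples of unstable geodesics. The convexity used in Section 4 is not available for them, and the ellipsoids of \cite{Ai} show that they cannot always be avoided.

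The round sphere is a natural test case. For $n=2$ all its widths are multiples of $2\pi$, as conjectured in \cite{Ai} and proved in \cite{CM}. We do not know whether this remains true for $1$-cycles in $S^3$.

Finally, one would like to count the junctions in Theorem \ref{multone}. Networks in negative curvature are stable under ambient deformations, so all the parameters of a sweepout should be accounted for by the ways of resolving junctions. This suggests that a min-max network whose junctions all have valence four has exactly $(n-1)p$ of them.

\appendix
\section{Polygonal sweepouts}

\begin{proof}[Proof of Proposition \ref{approx}]
By (S2) there is a $p$-sweepout $\Phi:X\to\cycles(M)$, continuous in the mass norm, with $\sup\mass(\Phi)<\omega_p+\varepsilon/2$. Let $\eta>0$ be small. Triangulate $X$ so that $\mass(\Phi(x)+\Phi(x'))<\eta$ whenever $x$ and $x'$ lie in a common simplex. Below, $C$ denotes constants that depend only on $\dim X$ and $M$.

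\emph{The vertices.}
Regard the tuple $(\Phi(v))_v$, indexed by the vertices of $X$, as a single rectifiable cycle with coefficients in the finite group $\prod_v\integer_2$. Give this group the norm $|a|=\sum_v|a_v|+\sum_{v,w}|a_v+a_w|$. The mass of the cycle is then
\begin{equation*}
\sum_v\mass(\Phi(v))+\sum_{v,w}\mass(\Phi(v)+\Phi(w)).
\end{equation*}
Embed $M$ isometrically in a Euclidean space. By \cite[\S5]{Fl}, our cycle is a flat limit of polygonal cycles in shrinking neighbourhoods of $M$, with converging masses. Project these to $M$ and inscribe fine geodesic polygons. Each term of the sum above is lower semicontinuous, so each term converges separately.

We obtain a finite list of segments, and sublists $E_v$, with the following properties. The sum of the segments in $E_v$ is a cycle within flat distance $\eta$ of $\Phi(v)$. Its length is less than $\mass(\Phi(v))+\eta$. For adjacent vertices $v,w$, the symmetric difference $E_v\triangle E_w$ has length less than $2\eta$.

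\emph{Notation.}
From here on, sums denote unions of unordered tuples of segments, without cancellation. Let $e^0$ be the constant segment at the midpoint of $e$, and put
\begin{equation*}
u_v=\sum_{e\in E_v}e+\sum_{e\notin E_v}e^0 .
\end{equation*}
For a simplex $\sigma$, let $D_\sigma$ be the union of the sets $E_v\triangle E_w$ over its vertices $v,w$. It has length at most $C\eta$. For a vertex $v$ of $\sigma$ write $u_v=A_\sigma+B_{\sigma,v}$, where $B_{\sigma,v}$ consists of the terms with $e\in D_\sigma$. Then $A_\sigma$ does not depend on $v$. Let $R_\sigma=2\sum_{e\in D_\sigma}e^0$. This is a reserve of constant segments.

Two intersecting balls lie in a ball whose radius is the sum of their radii. By induction on $\dim\sigma$ we can therefore choose a finite disjoint union $U_\sigma$ of closed balls, with sum of radii at most $C\eta$, that contains the segments of $D_\sigma$ and the sets $U_\tau$ of all faces $\tau$ of $\sigma$.

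\emph{The extension.}
We construct $\Psi$ skeleton by skeleton, so that on each simplex $\sigma$
\begin{equation}\label{form}
\Psi(x)=A_\sigma+\sum_{\tau\not\subset\sigma}R_\tau+S_\sigma(x).
\end{equation}
Here $S_\sigma$ is a continuous family of tuples of segments in $U_\sigma$, of total length at most $C\eta$. At a vertex put $\Psi(v)=u_v+\sum_\tau R_\tau$.

Suppose that $\Psi$ is defined on $\partial\sigma$. By the inductive hypothesis it has the form \eqref{form} there, with $S_\sigma=R_\sigma+S'$, where $S'(x)$ lies in $U_\sigma$ and has length at most $C\eta$. Fix a vertex $v$ of $\sigma$ and put $B=B_{\sigma,v}$. Since $\Psi(x)$ and $u_v$ are cycles, so is $S'(x)+B$.

First let the reserve $R_\sigma$ grow from the midpoints into $2B$. The segments grow in pairs, so no boundary appears. We arrive at $B+(S'(x)+B)$. Next contract the cycle $S'(x)+B$ to the centres of the balls of $U_\sigma$, by moving endpoints radially and rejoining them. In small balls this does not increase length.

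The result is $B$ together with some constant segments at the centres. The number of these in each ball does not depend on $x\in\partial\sigma$. For $\dim\sigma\geq2$ this holds because $\partial\sigma$ is connected. For an edge it holds because, at either end, $S'$ has one term for each $e\in D_\sigma$, lying in the ball that contains $e$. We have thus contracted $\Psi|_{\partial\sigma}$ to a constant map, through tuples of the form \eqref{form}. This gives the extension over $\sigma$.

Finally, subdivide every segment into $K$ equal parts, with $K$ large. We get a map $\Psi:X\to\poly_{N,K}$ with $\ell\circ\Psi\leq\sup\mass(\Phi)+C\eta$. By \eqref{form}, the cycle $[\Psi(x)]$ is within flat distance $C\eta$ of $\Phi(x)$. For small $\eta$, (S3) shows that $\Psi$ is a polygonal $p$-sweepout, and its length is less than $\omega_p+\varepsilon$.
\end{proof}

\end{document}
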